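# Invariant measures of the driven hard hexagon gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** Place particles on the triangular lattice, no two of them adjacent. Let each particle jump to its six neighbouring sites with constant rates $p_0,\dots,p_5$, and suppress the jumps that would break the constraint. We prove that the periodic Gibbs measures of Baxter's hard hexagon model are invariant if and only if $p_0+p_2+p_4=p_1+p_3+p_5$. This condition allows a drift of any size and direction. We thus obtain a two-dimensional driven lattice gas whose steady states are explicit, carry a current, and undergo a phase transition.

Two further results follow. Every ergodic invariant measure with density in $(0,2/9)$ is Gibbs, provided jumps occur along all three axes, and $2/9$ is sharp. The symmetric gas is a gradient system: after adding a vanishing amount of local resampling, we prove its hydrodynamic limit at all densities, across the phase transition, with an explicit coefficient.

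## 1 Introduction

### Some notation

We identify $\mathbb R^2$ with $\mathbb C$ and write $a\cdot b$ for the scalar product. Let $\omega=e^{i\pi/3}$ and let $\mathbb L=\mathbb Z+\mathbb Z\omega$ be the triangular lattice. The *height* of $a+b\omega$ is $b$. For $k\in\mathbb Z/6\mathbb Z$ put
$$u_k=\omega^k,\qquad v_k=u_k+u_{k+1}.$$
The neighbours of $x$ are the sites $x+u_k$, and $v_1=i\sqrt3$ is vertical. We set $\Lambda_n=\{a+b\omega:1\le a,b\le n\}$ and $\mathbb L_N=\mathbb L/N\mathbb L$.

A *configuration* is a set $\eta$ of pairwise non-adjacent sites, and $\eta_x=\mathbf 1_{x\in\eta}$. The sets of configurations on $\mathbb L$ and $\mathbb L_N$ are $\Omega$ and $\Omega_N$. We write $\eta-x$ and $\eta+y$ for the removal and the addition of a particle. A site is *free* if it and its neighbours are vacant.

Translations are denoted by $\tau_x$. For local functions, $f\simeq g$ means that $f-g$ is a finite sum of terms $\tau_ah-h$ with $h$ local. A probability measure $\nu$ on $\Omega$ is *homogeneous* if all translations preserve it, and *periodic* if a finite-index subgroup does. "Ergodic" refers to translations and "invariant" to the dynamics. The *density* of a homogeneous $\nu$ is $\nu(\eta_0)\in[0,1/3]$.

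### 1.1 Model and presentation of results

A *Gibbs measure* with fugacity $z=e^\lambda>0$ is a probability measure on $\Omega$ with the following property. Given the configuration outside a finite set, each admissible filling $\xi$ of that set has probability proportional to $z^{|\xi|}$. This is the hard hexagon model [1].

The jump $j=(x,k)$ takes a particle from $x$ to $x+u_k$, and its reverse is $\bar j=(x+u_k,k+3)$. Put $c_j(\eta)=1$ if the jump is *allowed*, that is, if $x\in\eta$ and $\eta^j:=\eta-x+(x+u_k)$ is a configuration. Otherwise put $c_j(\eta)=0$. For rates $p=(p_k)\in[0,\infty)^6$, the *hard hexagon gas* has generator
$$L_pf(\eta)=\sum_{x,k}p_k\,c_{x,k}(\eta)\,[f(\eta^{x,k})-f(\eta)].$$
A measure $\nu$ is invariant if and only if $\nu(L_pf)=0$ for all local $f$ [18, Chap. I].

The *drift* is $m=\sum_kp_ku_k$. For a periodic $\nu$, let $\sigma_k$ be the spatial average of $\nu(c_{x,k})$. The *mean current* is $J(\nu)=\sum_kp_k\sigma_ku_k$. We call $p$ *balanced* if
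$$\delta(p):=\sum_k(-1)^kp_k=0.$$
Since $u_0+u_2+u_4=0$, this is equivalent to
$$p_k-p_{k+3}=\tfrac23\,m\cdot u_k\quad\text{for all }k.\tag{1.1}$$

**The question.** Fredes and Marckert [9] ask which particle systems have a simple invariant law. They treat positive Markov laws on the line and product measures on $\mathbb Z^d$, and neither family can have a phase transition. The case of greatest physical interest goes back to Katz, Lebowitz and Spohn [16]: *can a short-range lattice gas in the plane carry a current while its invariant laws are explicit Markov fields with a phase transition?*

**The results.**

▪ The answer is yes. The periodic Gibbs measures are invariant for $L_p$ exactly when $p$ is balanced, and their current is nonzero when $m\ne0$ (Theorem 1.2).

▪ If jumps occur along all three axes, any other ergodic invariant measure of positive density is jammed and has density at least $2/9$ (Theorem 1.4).

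▪ The symmetric gas is a gradient system (Proposition 2.1). Its mean stress is the same in all coexisting phases (Theorem 2.2). This yields a hydrodynamic limit without any mixing assumption (Theorem 2.3).

### 1.2 Some pointers to related papers

For a reversible lattice gas, the *gradient condition* ensures that the Gibbs measures survive a constant driving field. It also reduces the diffusion coefficient to static quantities [3, 16, 21]. On the line, every finite-range interaction admits gradient rates (Nagahata [19]). De Carlo and Gabrielli [7] point out how difficult such examples are to find in higher dimension. The planar model of [16] has been solved in a limit where the ratio of two jump rates is infinite [2]. For the square-lattice analogue of our model, Dickman [8] found numerically that the drive changes both the location and the order of the transition.

Several planar dynamics of other kinds are known to preserve Gibbs measures. Künsch's irreversible dynamics for the Ising model [17] conserves no particles. Dynamics built from local cycles, as in [7], have no mean current. The growth processes on dimer and six-vertex configurations [5, 22] use moves of unbounded range. The recent model of [12] has a hard-square steady state, but it is reversible on its recurrent configurations.

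To our knowledge, Theorem 1.2 gives the first genuinely two-dimensional lattice gas of bounded range whose current-carrying steady states are explicit and have a phase transition. On the hydrodynamic side, the theorem of Varadhan and Yau [24] for interacting lattice gases assumes strong mixing and gives the coefficient by a variational formula.

We borrow several methods:

- the entropy arguments of Holley [14] and Guo–Papanicolaou–Varadhan [13];
- the $H^{-1}$ method [6, 10];
- mobile clusters and vanishing perturbations, from kinetically constrained gases [4, 11];
- the slowly varying cutoffs of Mermin–Wagner type arguments.

Theorem 2.2 plays the part of the virial theorem in [23]. Baxter's exact solution is not used in any proof.

### 1.3 Main results

The longer proofs are in Section 4.

#### 1.3.1 Invariant Gibbs measures

The analogue of the function $Z$ of [9] is the local difference between incoming and outgoing rates,
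$$Z_x=\sum_kp_k\,(c_{x+u_k,k+3}-c_{x,k}).$$
Also put $T^k_y=\eta_{y-u_k}\eta_{y-u_{k+2}}\eta_{y-u_{k+4}}$. This function detects a triangle of particles of side $\sqrt3$ centred at $y$. It depends on $k$ only through its parity, and the whole paper rests on this fact.

**Lemma 1.1.** *On $\Omega$,*
$$c_{x,k}=\eta_x-\eta_x\eta_{x+2u_k}-\eta_x\eta_{x+v_{k-1}}-\eta_x\eta_{x+v_k}+T^k_{x+u_k}.\tag{1.2}$$
*Consequently $Z_x$ depends only on the sites within distance $2$ of $x$, and*
$$c_{0,k}-c_{0,k+3}\simeq(-1)^k(T^0_0-T^1_0),\qquad Z_0\simeq-\delta(p)\,(T^0_0-T^1_0).\tag{1.3}$$

*Proof.* Among the neighbours of $x+u_k$, one is $x$ and two are adjacent to $x$. Only the other three can block the jump, so
$$c_{x,k}=\eta_x(1-\eta_{x+2u_k})(1-\eta_{x+v_{k-1}})(1-\eta_{x+v_k}).$$
The site $x+2u_k$ is adjacent to both $x+v_{k-1}$ and $x+v_k$. Hence the only term of degree at least three that survives the expansion is $\eta_x\eta_{x+v_{k-1}}\eta_{x+v_k}=T^k_{x+u_k}$. This proves (1.2). Since $\eta_0\eta_a\simeq\eta_0\eta_{-a}$, the terms of degree one and two cancel in $c_{0,k}-c_{0,k+3}$, which gives (1.3). ∎

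**Theorem 1.2.** *Let $N\ge7$. The following are equivalent.*

1. *$p$ is balanced.*
2. *The uniform measure on $\Omega_N$ is invariant for $L_p$.*
3. *Every periodic Gibbs measure, of every fugacity, is invariant for $L_p$.*
4. *Some Gibbs measure is invariant for $L_p$.*

*In that case, every periodic Gibbs measure $\mu$ has current*
$$J(\mu)=\tfrac13\sum_k\sigma_k\,(m\cdot u_k)\,u_k,\qquad\text{with all }\sigma_k>0.\tag{1.4}$$
*In particular $J(\mu)\cdot m>0$ when $m\neq0$.*

The number of particles is conserved. So condition 2 also gives the invariance of the canonical and grand canonical hard hexagon measures on the torus. When all $\sigma_k$ equal $\sigma$, formula (1.4) reads $J=\sigma m$.

#### 1.3.2 The other invariant measures

Some configurations allow no jump at all, so there are invariant measures that are not Gibbs. Fix $R=1400$; this value is not optimised.

**Definition 1.3.** A measure $\nu$ is *reversible* if $\nu(c_j(\eta)f(\eta^j))=\nu(c_{\bar j}f)$ for all jumps $j$ and bounded measurable $f$. This notion does not involve $p$, and Gibbs measures are reversible. A *hole* is a closed disc of radius $R$, centred at a site, that contains no particle. A measure is *jammed* if almost surely there is no hole.

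**Theorem 1.4.** *Let $p$ be balanced, with $p_k+p_{k+3}>0$ for all $k$. Let $\nu$ be homogeneous and ergodic, with density $\rho>0$.*

*(a) $\nu$ is invariant for $L_p$ if and only if it is reversible.*

*(b) If $\nu$ is invariant, then it is either Gibbs or jammed.*

*(c) If $\nu$ is invariant and jammed, then $\rho\ge2/9$. This value is attained.*

## 2 Extension to non-stationary states

In this section $L$ is the generator with all $p_k=1$. Define the matrix-valued *stress*
$$S_x=\sum_k\Big[\big(\tfrac12c_{x,k}+\eta_x\eta_{x+2u_k}-T^k_x\big)\,u_k\otimes u_k+\tfrac12\,\eta_x\eta_{x+v_k}\,v_k\otimes v_k\Big].$$
By (1.2), $\frac12\operatorname{tr}S_0\simeq h$, where
$$h(\eta)=\frac{\eta_0}4\sum_k\big(1+\eta_{2u_k}+\eta_{v_k}-\eta_{v_{k-1}}\eta_{v_k}\big).$$
We write $A:B=\sum A_{ab}B_{ab}$ for matrices.

**Proposition 2.1 (gradient property).** *For every $\eta\in\Omega_N$ and every smooth $N\mathbb L$-periodic vector field $F$,*
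$$\sum_{x,k}c_{x,k}\;u_k\cdot F(x+\tfrac12u_k)=\sum_x\nabla F(x):S_x+O\Big(\sum_x\max_{|y-x|\le2}|\nabla^2F(y)|\Big),\tag{2.1}$$
*with an absolute constant. In particular, the total instantaneous current $\sum_{x,k}c_{x,k}u_k$ vanishes in every configuration.*

*Proof.* By (1.2),
$$\sum_kc_{x,k}u_k=-\sum_k\eta_x\eta_{x+2u_k}u_k-\sum_k\eta_x\eta_{x+v_k}v_k+\sum_kT^k_{x+u_k}u_k.$$
Take the scalar product with $F(x)$ and sum over $x$. Symmetrise each pair term, and use $\sum_kT^k_yu_k=0$ for the triangles. This shows that $\sum_{x,k}c_{x,k}u_k\cdot F(x)$ is the sum over $x,k$ of
$$\tfrac12\eta_x\eta_{x+2u_k}u_k\cdot[F(x+2u_k)-F(x)]+\tfrac12\eta_x\eta_{x+v_k}v_k\cdot[F(x+v_k)-F(x)]+T^k_xu_k\cdot[F(x-u_k)-F(x)].$$
Now expand these three differences, and $F(x+\frac12u_k)-F(x)$, to first order. ∎

The current through a single bond is not itself a gradient. By (1.3), it also contains a circulation around the elementary triangles, which transports no mass (compare the decomposition in [7]).

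**Theorem 2.2.** *There is a continuous nondecreasing function $\Phi:[0,1/3]\to[0,1/2]$ such that every homogeneous Gibbs measure $\mu$ of density $\rho$ satisfies*
$$\mu(S_0)=\Phi(\rho)\,\mathrm{Id},\qquad\Phi(\rho)=\mu(h).$$
*On any open interval of $\lambda$ on which the homogeneous Gibbs measure $\mu_\lambda$ is unique,*
$$\frac{d}{d\lambda}\,\mu_\lambda(h)=\frac32\,\mu_\lambda(c_{0,0}).\tag{2.2}$$

Frozen configurations rule out a hydrodynamic limit for $L$ from arbitrary initial laws. As in [11], we remove this obstruction by a perturbation that disappears in the limit.

Let $\Pi_\Lambda$ resample the configuration in $\Lambda$ uniformly, given the outside and the number of particles. On $\Omega_N$ consider the generator
$$\mathcal L_N=N^2L+a_N\sum_{x\in\mathbb L_N}\sum_{n\le N/2}2^{-n}(\Pi_{x+\Lambda_n}-\mathrm{Id}),\qquad a_N\to\infty,\quad a_N/N\to0.$$
The sequence $a_N$ may diverge arbitrarily slowly. Let $\mathbb T=\mathbb C/\mathbb L$, with area normalised to one and $L^2$ product $\langle\cdot,\cdot\rangle$.

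**Theorem 2.3.** *Let $\rho_0:\mathbb T\to[0,1/3]$ be measurable, and let $\rho_t$ be the weak solution of*
$$\partial_t\rho=\Delta\Phi(\rho)$$
*starting from $\rho_0$. Let $\eta(t)$ have generator $\mathcal L_N$. Suppose that*
$$N^{-2}\sum_xG(x/N)\,\eta_x(t)\longrightarrow\langle\rho_t,G\rangle\quad\text{in probability, for all }G\in C(\mathbb T),$$
*holds at $t=0$. Then it holds at every $t>0$.*

A weak solution is a $[0,1/3]$-valued function satisfying $\langle\rho_t-\rho_0,G\rangle=\int_0^t\langle\Phi(\rho_s),\Delta G\rangle ds$ for smooth $G$. Its existence and uniqueness for continuous nondecreasing $\Phi$ are classical [25]. The initial profile may contain both fluid and crystalline regions.

## 3 Applications

### 3.1 Examples of balanced rates

▪ The rates $p_k=1+E\cdot u_k$, with $|E|\le1$, are balanced and have drift $3E$.

▪ Let the field $E$ be vertical and let $p_k=g(E\cdot u_k)$ for any $g\ge0$. Then $p_0=p_3$, $p_1=p_2$ and $p_4=p_5$, so $p$ is balanced. This covers the Metropolis, heat-bath and exponential rates at every field strength.

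▪ The rates $p_1=p_2=1$, with the others zero, are balanced. Here particles only move upwards.

One may also let particles evaporate at rate $\gamma>0$ and be deposited on free sites at rate $\gamma z$. The chain on $\Omega_N$ is then irreducible. For all balanced $p$, its unique invariant law is proportional to $z^{|\eta|}$.

### 3.2 A phase transition in a driven gas

We use two equilibrium facts. For $z<1/5$, Dobrushin's criterion gives a unique Gibbs measure, with exponentially decaying correlations. For large $z$ there are three distinct periodic Gibbs measures, each favouring one of the three cosets of $v_0\mathbb L$; see [15].

**Corollary 3.1.** *Let $p$ be as in Theorem 1.4, with $m\ne0$. For each $\rho\in(0,1/12)$ there is exactly one homogeneous ergodic invariant measure of density $\rho$, and its correlations decay exponentially. For all large $z$, the three crystalline Gibbs measures are invariant. All these measures carry a nonzero current.*

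*Proof.* A homogeneous Gibbs measure satisfies $z=\rho/\mu(0\text{ is free})$. If $\rho<1/12$, this gives $z\le\rho/(1-7\rho)<1/5$. Every density in $(0,1/3)$ is attained (Section 4.3, Step 2). Now apply Theorems 1.2 and 1.4. ∎

The static critical behaviour of these steady states is exactly the equilibrium one, whatever the drive. Baxter's solution [1] places the transition at $z_c=(11+5\sqrt5)/2$.

For the symmetric gas, (2.2) gives the diffusion coefficient $\Phi'(\rho)=3\sigma/(2\chi)$, wherever $\mu_\lambda$ is unique and $\chi=d\rho/d\lambda$ exists and is positive.

### 3.3 Hard squares

The same model on $\mathbb Z^2$ behaves differently. The configuration $\{(0,0),(2,0),(1,1)\}$ allows one jump up, two down, one left and one right. Its incoming and outgoing rates therefore agree only if $p_\uparrow=p_\downarrow$. Rotating this example shows that the uniform measure on a large torus is invariant only when there is no drift.

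## 4 Proofs

### 4.1 Proof of Theorem 1.2

If $\nu$ is reversible and $f$ is local, then
$$\nu(fZ_x)=\sum_kp_k\,\nu\big(c_{x,k}[f(\eta^{x,k})-f(\eta)]\big),\qquad\nu(L_pf)=\sum_x\nu(fZ_x).\tag{4.1}$$
In particular, $\nu(fZ_x)=0$ unless $f$ depends on a site within distance $1$ of $x$.

Invariance on tori does not directly give the invariance of each phase on the plane. The next lemma does, without any mixing hypothesis.

**Lemma 4.1.** *If $p$ is balanced, every periodic reversible measure $\nu$ is invariant for $L_p$.*

*Proof.* Let $\bar\nu$ be the average of the translates of $\nu$. It is homogeneous and reversible, and $\nu\le C\bar\nu$. Identify $\mathbb L$ with $\mathbb Z^2$. For local $g$, let $\gamma_g$ be the finite measure on $[-\pi,\pi)^2$ defined by
$$\bar\nu(g\,\tau_yg)=\int e^{i\theta\cdot y}\,\gamma_g(d\theta).$$

By (4.1), $\bar\nu(Z_0Z_y)=0$ for all but finitely many $y$. Hence $\gamma_{Z_0}=s(\theta)\,d\theta$ for a nonnegative trigonometric polynomial $s$.

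By (1.3), $Z_0=\sum_l(\tau_{a_l}g_l-g_l)$ for finitely many local $g_l$. Therefore $\gamma_{Z_0}\le C|\theta|^2\sum_l\gamma_{g_l}$, and so $\int s(\theta)|\theta|^{-2}d\theta<\infty$. In dimension two this forces $s(0)=0$. Since $s$ is smooth and nonnegative, $s(\theta)\le C|\theta|^2$.

By Parseval's identity, every finitely supported $\varphi$ satisfies
$$\nu\Big[\Big(\sum_x\varphi(x)Z_x\Big)^2\Big]\le C\sum_{x\sim y}(\varphi(x)-\varphi(y))^2.$$
Let $f$ be local. By (4.1), $\nu(L_pf)=\nu(f\sum_x\varphi(x)Z_x)$ whenever $\varphi=1$ on a certain finite set. The lattice is recurrent, so such $\varphi$ can be chosen with arbitrarily small Dirichlet sum. The Cauchy–Schwarz inequality gives $\nu(L_pf)=0$. ∎

• **1 ⇔ 2.** On the torus, $\sum_xZ_x(\eta)$ is the total rate into $\eta$ minus the total rate out of $\eta$. By (1.3) it equals $-\delta(p)\sum_x(T^0_x-T^1_x)$. This vanishes identically if $\delta(p)=0$. At the configuration $\triangle=\{u_1,u_3,u_5\}$ it equals $-\delta(p)$.

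• **1 ⇒ 3 ⇒ 4.** Use Lemma 4.1 and the existence of homogeneous Gibbs measures.

• **4 ⇒ 1.** Let $\mu$ be an invariant Gibbs measure and let $\Lambda$ be the disc of radius $10$ about $0$. Let $f_1$ and $f_2$ be the indicators of $\{\eta\cap\Lambda=\varnothing\}$ and $\{\eta\cap\Lambda=\triangle\}$. Adding $\triangle$ maps the first event onto the second and multiplies $\mu$ by $z^3$. It also changes $\sum_{|x|\le11}Z_x$ by $-\delta(p)$. By (4.1),
$$0=\mu(L_pf_2)-z^3\mu(L_pf_1)=-\delta(p)\,z^3\mu(f_1).$$
Since $\mu(f_1)>0$, we get $\delta(p)=0$.

• **The current.** Reversibility gives $\sigma_k=\sigma_{k+3}$, so $J=\frac12\sum_k(p_k-p_{k+3})\sigma_ku_k$. Formula (1.4) follows from (1.1). Gibbs measures charge every admissible finite pattern, so $\sigma_k>0$. ∎

### 4.2 Proof of Theorem 1.4

• **(a)** One implication is Lemma 4.1. For the other, let $\nu$ be invariant and let $\nu_\Lambda$ be its marginal on $\Lambda=\Lambda_n$. By invariance, no probability flows into a pattern of probability zero. We may therefore apply $\nu(L_pf)=0$ to $f=\log\nu_\Lambda$, defined arbitrarily on such patterns. This gives
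$$\sum_{j=(x,k):\,p_k>0}p_kA_j=0,\qquad A_j=\nu\Big(c_j\log\frac{\nu_\Lambda(\eta\cap\Lambda)}{\nu_\Lambda(\eta^j\cap\Lambda)}\Big).$$
We have $A_j=0$ if $j$ does not touch $\Lambda$. We always have $A_j\ge-1$, because $\log(s/t)\ge-t/s$ and $j$ acts injectively on patterns.

If $x$ is at distance more than $3$ from $\Lambda^c$, then $A_j=D^\Lambda_j+\sigma_k-\sigma_{k+3}$, where
$$D_j^\Lambda=\sum_{\xi\subset\Lambda:\,c_j(\xi)=1}\psi\big(\nu_\Lambda(\xi),\nu_\Lambda(\xi^j)\big),\qquad\psi(s,t)=s\log\frac st-s+t\ge0.$$
By (1.3), $\sum_kp_k(\sigma_k-\sigma_{k+3})=-\nu(Z_0)=0$. So the sum of $p_kD^\Lambda_j$ over these interior jumps is $O(n)$.

The function $\psi$ is convex and homogeneous of degree one, so $D_j^\Lambda$ increases with $\Lambda$. Let $\Lambda'$ be a fixed disc of radius at least $3$ about $0$. By homogeneity of $\nu$,
$$(n^2-O(n))\,p_kD^{\Lambda'}_{0,k}=O(n).$$
Hence $D^{\Lambda'}_{0,k}=0$ whenever $p_k>0$. As $\psi(s,t)=0$ only for $s=t$, the identity of Definition 1.3 holds for these jumps. The identities for $j$ and $\bar j$ are equivalent, so it holds for all jumps.

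• **(b)** Write $\eta\approx\eta'$ if finitely many allowed jumps lead from $\eta$ to $\eta'$. This is an equivalence relation. The following lemma is proved in Section 5.

**Lemma 4.2.** *If $\eta$ has a hole centred at $o$, then $\eta\approx\eta-x+o$ for every $x\in\eta$.*

Suppose that $\nu$ is not jammed. By ergodicity there are almost surely infinitely many holes. Let $x\in\eta$ and let $y$ be free. Choose a hole far from $y$ and apply the lemma to both $\eta$ and $\eta-x+y$. We obtain $\eta\approx\eta-x+y$.

The domain of the injective map $\eta\mapsto\eta-x+y$ thus splits into countably many pieces, on each of which the map is a fixed composition of allowed jumps. By (a), the map preserves $\nu$.

Let $\Lambda$ be a finite set containing $0$ and its neighbours. Let $\xi\subset\Lambda$ be a pattern in which $0$ is free. For $y$ far from $\Lambda$ we have shown that
$$\nu(\eta\cap\Lambda=\xi\cup\{0\},\ y\text{ free})=\nu(\eta\cap\Lambda=\xi,\ y\in\eta).$$
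Average over $y$ and use the ergodic theorem. With $q=\nu(0\text{ is free})$, this gives
$$q\,\nu_\Lambda(\xi\cup\{0\})=\rho\,\nu_\Lambda(\xi).\tag{4.2}$$
Here $q>0$ because holes exist. Adding particles one at a time, we conclude that $\nu$ is Gibbs with $z=\rho/q$.

• **(c)** By reversibility, for $\nu$-almost every $\eta$, no configuration $\xi\approx\eta$ has a hole. Fix such an $\eta$ for which $P:=|\eta\cap\Lambda_n|\sim\rho n^2$. Among the configurations reachable by jumps inside $\Lambda_n$, let $\xi$ maximise $\sum_{x\in\xi\cap\Lambda_n}\operatorname{Re}x$.

Put $M_k=\sum_{x\in\Lambda_n}c_{x,k}(\xi)$. Maximality gives $M_5,M_0,M_1=O(n)$. By (1.3),
$$M_3+M_4=M_0+M_1+O(n),\qquad M_3+M_2=M_0+M_5+O(n).$$
So every $M_k$ is $O(n)$.

Say that a vacant site has *type* $l$ if it has $l$ occupied neighbours, and let $n_l$ count such sites in $\Lambda_n$. A site of type 1 is the target of an allowed jump. Hence $n_1=O(n)$.

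Let $y$ be a free site at distance more than $R+3$ from $\Lambda_n^c$ and from all sites of type 1. The occupied neighbours of $y+u_k$ lie among $y+v_{k-1}$, $y+2u_k$ and $y+v_k$. As $y+u_k$ is not of type 1, either it is free, or both $y+v_{k-1}$ and $y+v_k$ are occupied. Consecutive values of $k$ share one of these sites, so the same alternative holds for all six neighbours of $y$.

If all six were free, the same argument would apply to each of them, since each has the free neighbour $y$. Iterating would produce a hole. So all six have type 2, and $y$ is the only free neighbour of each. It follows that $6n_0\le n_2+O(n)$.

Counting the edges at particles gives $2n_2+3n_3=6P+O(n)$. Therefore
$$n^2-P\le\tfrac76n_2+n_3+O(n)\le\tfrac7{12}(2n_2+3n_3)+O(n)=\tfrac72P+O(n),$$
and $\rho\ge2/9$.

Finally, the honeycomb $v_0\mathbb L\setminus3\mathbb L$ has density $2/9$. Each of its particles $x$ has a particle at $x+v_k$ for all even $k$ or for all odd $k$, so no jump is allowed. The uniform law on its translates is ergodic, invariant and jammed. ∎

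### 4.3 Proof of Theorem 2.2

**Step 1: comparison of two phases.** Let $\mu,\mu'$ be homogeneous Gibbs measures with parameters $\lambda\le\lambda'$. Let $e$ be the upward unit vector, and put $s=e\cdot\mu(S_0)e$ and $s'=e\cdot\mu'(S_0)e$. We prove that $s\le s'$ by driving particles across an interface between the two phases.

For even $N$, let $A$ and $A'$ be the sets of sites $a+b\omega\in\mathbb L_N$ with $0<a<N$ and, respectively, $-N/2<b<0$ and $0<b<N/2$. Let $\nu_0$ be the law of independent samples of $\mu$ on $A$ and of $\mu'$ on $A'$, with the other sites vacant. Put $\lambda_x=\lambda$ at heights in $(-N/2,0]$ and $\lambda_x=\lambda'$ elsewhere. Let $\pi(\eta)=\Xi^{-1}\exp\sum_x\lambda_x\eta_x$ be the corresponding probability measure on $\Omega_N$.

By the Gibbs property, $\nu_0(\eta)\le\Xi_\circ^{-1}\exp\sum_x\lambda_x\eta_x$. Here $\Xi_\circ$ is the partition function of the set of sites of $A\cup A'$ with no neighbour outside $A\cup A'$. That set misses only $O(N)$ sites, so $\Xi\le e^{CN}\Xi_\circ$. Hence the relative entropy satisfies $H(\nu_0|\pi)\le CN$.

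Take $p_1=p_2=1$ and the other rates zero. Then $p$ is balanced and $m=\sqrt3\,e$. Let $\varphi\ge0$ be a smooth function on $\mathbb T$ that depends only on the height, is supported at heights in $(-1/4,1/4)$, and equals $1$ at height $0$. Perform each allowed jump $j=(x,k)$ at rate
$$r_j=p_k\,\varphi\big((x+\tfrac12u_k)/N\big),$$
and let $\nu_t$ be the law at time $t$.

No jump of positive rate decreases $\pi$. Using $\log a\le a-1$, we get for $t>0$
$$\frac d{dt}H(\nu_t|\pi)\le\sum_{j,\eta}r_jc_j(\eta)\nu_t(\eta)\log\frac{\nu_t(\eta^j)}{\nu_t(\eta)}\le\sum_jr_j\,\nu_t(c_{\bar j}-c_j).$$
Apply (1.1), and then (2.1) with $F=\frac23\varphi(\cdot/N)\,m$. The right-hand side becomes
$$-\frac2{3N}\sum_x\nabla\varphi(x/N)\cdot\nu_t(S_x)\,m+O(1).\tag{4.3}$$

Fix $t$, and let $x/N$ tend to a point $r$ interior to the region occupied by $A/N$. Near $x$, the initial law is that of $\mu$ and the rates tend to $\varphi(r)p$. The rates are bounded and of finite range. By the graphical construction, the law near $x$ at time $t$ therefore converges to that of the infinite system with rates $\varphi(r)p$ started from $\mu$. By Theorem 1.2, this law is $\mu$. The same holds for $A'$ and $\mu'$.

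The function $\varphi$ goes from $0$ to $1$ across $A/N$, and from $1$ to $0$ across $A'/N$. Integrate (4.3) in time and use dominated convergence. We obtain
$$0\le H(\nu_t|\pi)\le CN-c\,t\,N(s-s')+o(N),$$
where $C$ and $c>0$ do not depend on $t$. Letting $N\to\infty$ and then $t\to\infty$ gives $s\le s'$.

**Step 2: the function $\Phi$.** By Step 1, $e\cdot\mu(S_0)e$ depends only on $\lambda$ and is nondecreasing in $\lambda$. Rotating $\mu$ by $\pi/3$ gives a Gibbs measure with the same $\lambda$. So the quadratic form $\mu(S_0)$ takes the same value at $e$, $\omega e$ and $\omega^2e$. It is therefore scalar, and taking the trace gives $\mu(S_0)=\mu(h)\,\mathrm{Id}$.

Let $\mathcal P(\lambda)$ be the pressure, which is convex. We use two standard facts [20, Chaps. 3–4]. The homogeneous Gibbs measures are the maximisers of specific entropy plus $\lambda$ times density. Their densities fill the interval $[\mathcal P'(\lambda-),\mathcal P'(\lambda+)]$.

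We have $0\le\mathcal P\le\log(1+e^\lambda)$, and $\lambda/3\le\mathcal P\le\lambda/3+\log2$ for $\lambda\ge0$. So the densities tend to $0$ and $1/3$ as $\lambda\to-\infty$ and $+\infty$, and every $\rho\in(0,1/3)$ occurs. If two values of $\lambda$ shared a density, they would share a maximiser. This is impossible because $z=\rho/\mu(0\text{ is free})$. Thus $\lambda$, and with it $\mu(h)$, is a nondecreasing function of $\rho$.

Let $\mathcal G$ be the closure of the set of homogeneous Gibbs measures. It contains two further elements. One is the empty configuration. The other is the uniform law on the three cosets of $v_0\mathbb L$, which is the only homogeneous measure of density $1/3$. For these, $\mu(h)$ equals $0$ and $1/2$.

The graph of $\Phi$ is a continuous image of the compact set $\mathcal G$, so $\Phi$ is continuous. Moreover
$$\mu(S_0)=\Phi(\mu(\eta_0))\,\mathrm{Id}\qquad\text{for all }\mu\in\mathcal G.\tag{4.4}$$

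**Step 3: proof of (2.2).** Let $\lambda(\cdot)$ be a smooth function on $\mathbb T$ with values in the interval of uniqueness. Let $\pi\propto\exp\sum_x\lambda(x/N)\eta_x$ on $\Omega_N$. For $j=(x,k)$,
$$\pi(c_j)-\pi(c_{\bar j})=-N^{-1}\pi(c_j)\,u_k\cdot\nabla\lambda(x/N)+O(N^{-2}).$$
Average the translates of $\pi$ over a macroscopic neighbourhood of $r$. Let $N\to\infty$ and then shrink the neighbourhood. Every limit point is homogeneous and Gibbs with parameter $\lambda(r)$, so it equals $\mu_{\lambda(r)}$. By uniqueness, this measure is rotation invariant and continuous in $r$.

Now take the $\pi$-expectation of (2.1) for a field $F(\cdot/N)$, pair $j$ with $\bar j$, and divide by $N$. Since $\sum_ku_k\otimes u_k=3\,\mathrm{Id}$, the limit is
$$-\frac32\int\mu_{\lambda(r)}(c_{0,0})\,\nabla\lambda\cdot F\,dr=\int\mu_{\lambda(r)}(h)\operatorname{div}F\,dr.$$
As $F$ and $\lambda(\cdot)$ are arbitrary, (2.2) follows. ∎

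### 4.4 Proof of Theorem 2.3

Fix $t>0$. Let $\alpha$ be a smooth compactly supported probability density, and let $\alpha_\varepsilon=\varepsilon^{-2}\alpha(\cdot/\varepsilon)$. For $\ell\ge1$ define the uniformly bounded functions
$$\rho^\ell(r)=N^{-2}\sum_x\alpha_{\ell/N}(r-x/N)\,\eta_x,\qquad S^\ell(r)=N^{-2}\sum_x\alpha_{\ell/N}(r-x/N)\,S_x.$$
Extend $\Phi$ by a constant beyond $1/3$, and put $W^\ell=\|S^\ell-\Phi(\rho^\ell)\,\mathrm{Id}\|_2$.

Let $\bar\nu_N$ be the law of the process, averaged over translations and over times in $[0,t]$. It suffices to argue along a subsequence on which $\bar\nu_N$ converges locally to a homogeneous measure $\nu$.

**Step 1: local equilibrium.** Let $f_N$ be the density of $\bar\nu_N$ with respect to the uniform law $\pi$ on $\Omega_N$. The generator $\mathcal L_N$ is symmetric in $L^2(\pi)$, and the initial relative entropy is at most $N^2\log2$. The entropy production bound and the convexity of the Dirichlet form [13] give
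$$\big\|\sqrt{f_N}-\Pi_{\Lambda_n}\sqrt{f_N}\big\|^2_{L^2(\pi)}\le C\,2^n/(t\,a_N)\longrightarrow0.$$
Since $\Pi_{\Lambda_n}$ is a conditional expectation under $\pi$, it follows that $\nu(\Pi_{\Lambda_n}g)=\nu(g)$ for every local $g$.

So $\nu$ is preserved by all admissible finite rearrangements of particles. Such rearrangements do not change spatial averages. Hence almost every ergodic component has the same property, and so satisfies (4.2).

A component with $q>0$ is Gibbs or empty. A component with $q=0$ has density $1/3$. Otherwise the particles in a large box could be rearranged on one sublattice, away from the boundary, so as to leave a free site. Thus almost every component lies in $\mathcal G$.

By (4.4), the continuity of $\Phi$ and the mean ergodic theorem,
$$\lim_{\ell\to\infty}\limsup_{N\to\infty}\int_0^t\mathbb E\,W^\ell(\eta(s))\,ds=0.\tag{4.5}$$

**Step 2: the $H^{-1}$ estimate.** Let $\kappa=\int(\rho^\ell-\rho_s)\,dr$. It is constant in time, and $\mathbb E|\kappa|\to0$. Let $U$ be the mean-zero solution of $-\Delta U=\rho^\ell-\rho_s-\kappa$, and put
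$$Y(s,\eta)=\|\nabla U\|_2^2=\|\rho^\ell-\rho_s-\kappa\|^2_{H^{-1}}.$$
The function $\Delta U$ is bounded, so $\|\nabla U\|_\infty+\|\nabla^2U\|_2\le C$.

*Time derivative.* The weak equation shows that $Y$ is Lipschitz in $s$, with $\partial_sY=-2\langle\Delta U,\Phi(\rho_s)\rangle$ for almost every $s$.

*Effect of one move.* If a particle moves a distance $d$, then $\rho^\ell$ changes by a function $\beta$ with
$$|\langle\beta,U\rangle|\le CdN^{-3},\qquad\|\beta\|_{H^{-1}}\le dN^{-3}\|\alpha_{\ell/N}\|_2\le CdN^{-2}\ell^{-1}.$$
The resulting change of $Y$ is $2\langle\beta,U\rangle+\|\beta\|^2_{H^{-1}}$.

*Resampling.* A resampling of $x+\Lambda_n$ moves at most $n^2$ particles, each by at most $2n$. So the resampling part of $\mathcal L_NY$ is $O(a_N/N)$.

*Jumps.* The quadratic terms in $N^2LY$ add up to $O(\ell^{-2})$. For the linear terms, put $G(y)=\int\alpha_{\ell/N}(r-y)U(r)\,dr$. The midpoint rule and (2.1) give
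$$2\sum_{x,k}c_{x,k}\big[G(\tfrac{x+u_k}N)-G(\tfrac xN)\big]=2\langle\nabla^2U,S^\ell\rangle+O\Big(N^{-3}\sum_x\max_{|y-x|\le2}|\nabla^3G(y/N)|\Big).$$
In the error term, put one derivative on $\alpha_{\ell/N}$ and two on $U$. It is then $O(\ell^{-1}\|\nabla^2U\|_1)=O(\ell^{-1})$.

Collecting these estimates,
$$(\partial_s+\mathcal L_N)Y\le-2\big\langle\rho^\ell-\rho_s,\ \Phi(\rho^\ell)-\Phi(\rho_s)\big\rangle+C\big(W^\ell+|\kappa|+\ell^{-1}+a_N/N\big).$$
The first term is nonpositive because $\Phi$ is nondecreasing.

At time $0$, the function $\rho^\ell-\rho_0$ is bounded and each of its Fourier coefficients tends to $0$ in probability. Hence $\mathbb EY(0,\eta(0))\to0$. Dynkin's formula and (4.5) now give
$$\lim_{\ell\to\infty}\limsup_{N\to\infty}\mathbb E\,Y(t,\eta(t))=0.$$
For a smooth test function $G$, the empirical average differs from $\langle\rho_t,G\rangle$ by at most $C_G(\sqrt Y+|\kappa|+\ell/N)$. Continuous test functions follow by approximation. ∎

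## 5 Annexe: proof of Lemma 4.2

The idea is to send a gap along a strip, restoring the configuration behind it.

A *strip* of integer width $w\ge3$ is a set $V=\{x\in\mathbb L:a\le\operatorname{Re}x\le a+w\}$ with $a\in\frac12\mathbb Z$. Order its sites by height, and then by real part. A *$K$-block* of a configuration $\xi$ is a set of $K$ consecutive elements of $\xi\cap V$.

**Lemma 5.1.** *Let $K\ge4(w+1)$.*

*(i) Let $x,y\in V$ be free for $\zeta$, with heights differing by at least $4$. Suppose that no particle of $\zeta\cap V$ has height strictly between theirs. Then $\zeta+x\approx\zeta+y$.*

*(ii) If $I$ and $I'$ are $K$-blocks of $\xi$, then $\xi\setminus I\approx\xi\setminus I'$.*

*(iii) If $I$ is a $K$-block of $\xi$ and $x,y\in(\xi\cap V)\setminus I$, then $(\xi\setminus I)-x\approx(\xi\setminus I)-y$.*

*Proof.* (i) It suffices to join $x$ to $y$ by a path of sites that are free for $\zeta$. Suppose $x$ is the higher one. From a site with real part at least $a+w/2$, step by $u_4$. From any other site, step by $u_5$. Since $w\ge3$, the three sites that could block such a step lie in $V$, one or two rows lower. So two steps can be made from $x$. They end at a site with real part in $[a+1,a+w-1]$.

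Symmetrically, make two upward steps from $y$. Both paths end among the sites with real part in $[a+1,a+w-1]$ that are at least two rows below $x$ and two rows above $y$. These sites are all free and form a connected set.

(ii) Let $x_0,\dots,x_K$ be consecutive in $\xi\cap V$. A row of $V$ has at most $w+1$ sites, so the heights of $x_0$ and $x_K$ differ by at least $4$. Apply (i) to $\zeta=\xi\setminus\{x_0,\dots,x_K\}$. This shifts the removed block by one place, and we iterate.

(iii) Let $I_x$ and $I_y$ be $(K+1)$-blocks of $\xi$ containing $x$ and $y$ respectively. Both $I$ and $I_x-x$ are $K$-blocks of $\xi-x$, and likewise for $y$. By (ii),
$$(\xi\setminus I)-x\approx\xi\setminus I_x\approx\xi\setminus I_y\approx(\xi\setminus I)-y.\qquad∎$$

By symmetry, the lemma also holds for strips rotated by a multiple of $\pi/3$.

*Proof of Lemma 4.2.* Take $o$ to be the origin, and let $V=\{|\operatorname{Re}|\le15\}$ and $K=800$. Put
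$$I=\{v_1,2v_1,\dots,Kv_1\},\qquad\xi=\eta\cup I\cup\{o\}.$$
The hole has radius $1400$, so $\xi$ is a configuration, and both $I$ and $I+o$ are blocks of $\xi$ in $V$. If $x\in V$, Lemma 5.1(iii) with $y=o$ gives the result.

Suppose $x\notin V$. Let $V'$ be the strip of width $3$ with axis $x+\mathbb Rv_0$. Let $b_*$ be the height at which this axis meets the imaginary axis. The sites of $V\cap V'$ lie in the *window* formed by the sites of $V$ with height within $12$ of $b_*$. The window has at most $25\cdot31<K$ sites.

*First, empty the crossing.* Let $I'$ consist of the $K+1$ particles of $\xi\cap V$ whose heights are closest to $b_*$, with ties broken so that $I'$ is a block. By (ii), $\eta\approx\zeta:=\xi\setminus I'$. The configuration $\zeta$ has no particle in the window.

*Next, bring $x$ to the crossing.* Choose a set $B$ of $17$ consecutive points of $x+\mathbb Zv_0$ with real parts in $[-14,14]$, and let $y$ be the last of them. Their neighbours lie in $V\cap V'$. So does the portion of $V'$ between the first and the last of them. Hence $\zeta\cup B$ is a configuration, and $B-y$ is a $16$-block of it in $V'$. Applying (iii) in $V'$ gives $\zeta\approx\zeta-x+y$.

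*Finally, return the gap to the hole.* The block $I'$ spans at least $26$ rows. So one of its two ends, $y'$, differs in height from $y$ by at least $4$. A particle of $\xi\cap V$ with height strictly between theirs is either in the window or strictly closer to $b_*$ than $y'$. In both cases it belongs to $I'$. By (i) and then (ii),
$$\zeta-x+y\ \approx\ \zeta-x+y'=(\xi-x)\setminus(I'-y')\ \approx\ (\xi-x)\setminus I=\eta-x+o.\qquad∎$$

## References

[1] R. J. Baxter. Hard hexagons: exact solution. *J. Phys. A* 13 (1980).

[2] H. van Beijeren and L. S. Schulman. Phase transitions in lattice-gas models far from equilibrium. *Phys. Rev. Lett.* 53 (1984).

[3] L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio and C. Landim. Stochastic interacting particle systems out of equilibrium. arXiv:0705.1247.

[4] L. Bertini and C. Toninelli. Exclusion processes with degenerate rates: convergence to equilibrium and tagged particle. arXiv:cond-mat/0304694.

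[5] A. Borodin and A. Bufetov. An irreversible local Markov chain that preserves the six vertex model on a torus. arXiv:1509.05070.

[6] C.-C. Chang and H.-T. Yau. Fluctuations of one dimensional Ginzburg–Landau models in nonequilibrium. *Comm. Math. Phys.* 145 (1992).

[7] L. De Carlo and D. Gabrielli. Gibbsian stationary non equilibrium states. arXiv:1703.02418.

[8] R. Dickman. First- and second-order phase transitions in a driven lattice gas with nearest-neighbor exclusion. arXiv:cond-mat/0009339.

[9] L. Fredes and J.-F. Marckert. Invariant measures of interacting particle systems: algebraic aspects. arXiv:1711.07713.

[10] T. Funaki and H. Spohn. Motion by mean curvature from the Ginzburg–Landau $\nabla\phi$ interface model. *Comm. Math. Phys.* 185 (1997).

[11] P. Gonçalves, C. Landim and C. Toninelli. Hydrodynamic limit for a particle system with degenerate rates. arXiv:0704.2242.

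[12] C. Guha Ray, A. Banerjee and P. K. Mohanty. Towards a matrix product ansatz in two dimensions. arXiv:2605.20160.

[13] M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. *Comm. Math. Phys.* 118 (1988).

[14] R. Holley. Free energy in a Markovian model of a lattice spin system. *Comm. Math. Phys.* 23 (1971).

[15] I. Jauslin and J. L. Lebowitz. High-fugacity expansion, Lee–Yang zeros and order-disorder transitions in hard-core lattice systems. arXiv:1708.01912.

[16] S. Katz, J. L. Lebowitz and H. Spohn. Nonequilibrium steady states of stochastic lattice gas models of fast ionic conductors. *J. Stat. Phys.* 34 (1984).

[17] H. Künsch. Non reversible stationary measures for infinite interacting particle systems. *Z. Wahrsch. Verw. Gebiete* 66 (1984).

[18] T. M. Liggett. *Interacting Particle Systems*. Springer, 1985.

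[19] Y. Nagahata. The gradient condition for one-dimensional symmetric exclusion processes. *J. Stat. Phys.* 91 (1998).

[20] D. Ruelle. *Thermodynamic Formalism*, 2nd ed. Cambridge University Press, 2004.

[21] H. Spohn. *Large Scale Dynamics of Interacting Particles*. Springer, 1991.

[22] F. L. Toninelli. A (2+1)-dimensional growth process with explicit stationary measures. arXiv:1503.05339.

[23] S. R. S. Varadhan. Scaling limits for interacting diffusions. *Comm. Math. Phys.* 135 (1991).

[24] S. R. S. Varadhan and H.-T. Yau. Diffusive limit of lattice gas with mixing conditions. *Asian J. Math.* 1 (1997).

[25] J. L. Vázquez. *The Porous Medium Equation: Mathematical Theory*. Oxford University Press, 2007.
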